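\documentclass[12pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{con}[thm]{Question}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\def\O{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\hi}{\le_\infty}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Jac}{\operatorname{Jac}}

\title{Degenerations of Artin algebras of large rank}
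\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The stable hierarchy of Koncki and Rim\'anyi orders Artin algebras by adjacency of the corresponding singularities. In the Mather range it is computed by Thom polynomials. We study it for algebras of bounded embedding dimension and unbounded rank, where moduli and non-smoothable algebras occur.

Our first main result says that rank is asymptotically the only obstruction. Let $I$ be any ideal of finite colength in $m$ variables. Every Artin algebra of embedding dimension at most $m$, of order at most $\delta k$, and of rank at most $1-\varepsilon$ times the colength of $I^k$ degenerates to a quotient of $\O/I^k$. Here $\delta>0$ depends only on $I$ and $\varepsilon$. We also obtain an asymptotically sharp interpolation theorem for arbitrary finite schemes on smooth projective varieties.

Our second main result is a numerical criterion, necessary and sufficient up to a constant factor, for an arbitrary algebra to lie above a quasi-homogeneous algebra with relations of comparable degrees. It uses only the weights of the latter. For semi-quasihomogeneous hypersurface singularities in any dimension it gives a converse, up to a constant factor, to the semicontinuity of Teissier's sectional Milnor numbers.
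\end{abstract}

\maketitle

\section{Introduction}

Let $Q$ and $R$ be commutative finite-dimensional complex algebras. Following Koncki and Rim\'anyi \cite{KR}, we write $Q\hi R$ if the multisingularity with algebra $R$ appears arbitrarily close to a stable multisingularity with algebra $Q$, in some relative dimension. This partial order is the \emph{stable hierarchy}. For algebras of equal rank it is the degeneration order of deformation theory.

It is shown in \cite{KR} that in the Mather range the hierarchy can be read off from the symmetries of the algebras, through Thom polynomials. The local algebras in that range form a finite list and have rank at most $9$. Beyond it there are moduli and non-smoothable algebras, and no list is available. In this paper we show that for large rank the hierarchy is nevertheless governed by a few numbers, in two general situations. In both, $R$ has arbitrary analytic type and any number of local factors.

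\medskip
Our first main result, Theorem~\ref{thm:powers}, concerns thickenings of an arbitrary local algebra $\O/I$, where $\O=\CC\{x_1,\dots,x_m\}$. If $\O/I^k\hi R$, then $R$ has embedding dimension at most $m$ and $\dim R\le\dim\O/I^k$. We prove that these conditions are nearly sufficient. For every $\varepsilon>0$ there is $\delta>0$ such that, for all $k$ and all $R$ of embedding dimension at most $m$,
\[
\ord R\le\delta k\ \text{ and }\ \dim R\le(1-\varepsilon)\dim\O/I^k
\quad\Longrightarrow\quad \O/I^k\hi R\,.
\]
The hypothesis on the order only says that $\Spec R$ contains no fat point of multiplicity above $\delta k$. It cannot be dropped, see Remark~\ref{rem:sharp}.

Our second main result, Theorem~\ref{thm:weights}, shows that symmetry data still control the hierarchy outside the Mather range. Let $Q$ be quasi-homogeneous with weights $1/b_1\ge\dots\ge1/b_m$ and with relations of degree comparable to $1$. Let $\ell_j(R)$ be the length of a general $j$-dimensional section of $\Spec R$. Then the inequalities
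\[
\ell_j(R)\lesssim b_1b_2\cdots b_j\qquad (j=1,\dots,m)
\]
are necessary and sufficient for $Q\hi R$, with constants independent of the weights and of $R$. The same method applies to the adjacency problem for functions (Theorem~\ref{thm:hyper}). A semi-quasihomogeneous singularity $f$ deforms to \emph{every} collection of isolated singularities whose sectional Milnor numbers are at most a fixed fraction of those of $f$.

Both results rest on Theorem~\ref{thm:fat}, which treats weighted fat points with an error term that is uniform in the weights. Its proof uses an explicit degeneration of monomial ideals, which we call a \emph{fold}. A fold sorts a sequence of integers attached to the staircase. Performed in the right order, folds bound the slopes of the staircase from above while keeping an existing bound from below, and so they push it into a simplex of almost the same volume. The passage to an arbitrary ideal $I$ needs a second idea: one curvilinear scheme can be spread over all the branches of a singular curve, with an error bounded by the $\delta$-invariant.

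\medskip
The closest earlier work is on interpolation. Fat points of bounded multiplicity are covered by the theorem of Alexander and Hirschowitz \cite{AH}, curvilinear schemes by \cite{CM}, and planar schemes of multiplicity two by \cite{Roe}. For many fat points of equal multiplicity, the volume bound on Seshadri constants is asymptotically sharp \cite{Ku}, and it was recently shown to be attained \cite{OAI}; see also \cite{Ito}. These results are sharper than ours for the schemes they cover. For \emph{arbitrary} schemes, the best result we know is Shustin's \cite{Sh2}: a general embedding in the plane imposes independent conditions on curves of degree $d$ if the length is at most about $3/8$ of the dimension of the space of such curves. He asks there what should replace the Harbourne--Hirschowitz conjecture for arbitrary schemes. Corollary~\ref{cor:interp} gives an asymptotic answer, with $1-\varepsilon$ in place of $3/8$, on every smooth projective variety.

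Several of our tools are borrowed. Specializing to staircases goes back to \cite{Ha,Hi}, see also \cite{Ev}. Compression of monomials by a Vandermonde determinant is a standard device, used for instance in \cite{OAI,Ito}. Realizing singularities through associated finite schemes is the method of \cite{GLS,Sh2}, and deformations obtained by adding terms of lower weight are studied in \cite{Sh1}. The formulations of our main results were suggested by symplectic packing stability \cite{Bi,BH} and by Guth's theorem on polydisks \cite{Gu}. No symplectic geometry is used.

\medskip
\noindent\emph{A note to experts.} Our criteria are not exact. They leave undecided a window of relative size $\varepsilon$ in the first result and a bounded factor in the second. In exchange they need no classification, no Thom polynomial, and no smoothability assumption.

\medskip
The base field is $\CC$, and $\m\subset\O$ is the maximal ideal. The \emph{rank} of an algebra is its dimension as a vector space. A nonzero Artin algebra $R$ with local factors $R_1,\dots,R_r$ has \emph{corank at most $m$} if every $R_p$ is a quotient of $\O$. Unless stated otherwise $m\ge2$. The letter $C$ denotes positive constants that depend only on $m$ and may change from line to line.

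\section{Stable hierarchy}

\subsection{Flat families}
We say that $R$ \emph{degenerates} to $B$ if there is a finite flat family of algebras over a disc whose fiber over $0$ is $B$ and whose other fibers are isomorphic to $R$. The relation $\hi$ is transitive, and we use the following three properties without further comment.
\begin{itemize}
\item If $R$ degenerates to $B$, then $B\hi R$ \cite[Cor.~9.2]{KR}.
\item If $B$ is a nonzero quotient of a local algebra $Q$, then $Q\hi B$ \cite[Cor.~6.16]{KR}.
\item If $Q_p$ is local and $Q_p\hi R_p$ for every $p$, then $\prod Q_p\hi\prod R_p$ \cite[Prop.~6.4]{KR}.
\end{itemize}

\begin{lemma}\label{lem:family}
Let $Q=\O/I$ and suppose that $Q\hi R$. There is a flat family of finite subschemes $Z_t\subset\CC^m$ over a disc, with $Z_0\subset\Spec Q$ and $Z_t\simeq\Spec R$ for $t\ne0$. Every $f\in I$ belongs to a holomorphic family $f_t$ with $f_0=f$ and $f_t|_{Z_t}=0$.
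\end{lemma}
\begin{proof}
Let $\theta$ be a finite stable germ with algebra $Q$ such that $0$ lies in the closure of the target locus of $R$. By curve selection there is an arc $\gamma$ with $\gamma(0)=0$ whose other points lie in that locus. Let $\B$ be the pullback by $\gamma$ of the direct image under $\theta$ of the structure sheaf, modulo torsion. It is a finite flat family with general fiber $R$, and its special fiber is a quotient of $Q$. Lift the images of $x_1,\dots,x_m$ to $\B$. By Nakayama's lemma the lifts embed the family in $\CC^m$.

Choose polynomials $h_i$ that give a basis of $\B$. Then $f|_{Z_t}=\sum c_i(t)h_i$ with $c_i(0)=0$, and we put $f_t=f-\sum c_i(t)h_i$.
\end{proof}

\subsection{Sectional lengths}
\begin{df}
For a local algebra $R$ of corank at most $m$ and $1\le j\le m$, put
\[
\ell_j(R)=\min\ \dim R/(u_{j+1},\dots,u_m)\,,
\]
where the $u_i$ range over the maximal ideal. If $R=\O/J$, then $\ord R$ is the largest $s$ with $J\subset\m^s$. For a product $R=\prod R_p$ put
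\[
\ell_j(R)=\max_p\ell_j(R_p)\quad(j<m),\qquad \ell_m(R)=\dim R,\qquad \ord R=\max_p\ord R_p\,.
\]
\end{df}
For $j<m$ we have $\ell_j(R)=1$ if and only if $R$ has corank at most $m-j$.

\begin{pro}\label{pro:semicont}
If $Q=\O/I$ and $Q\hi R$, then $\ell_j(R)\le\ell_j(Q)$ for all $j$.
\end{pro}
\begin{proof}
Take $Z_t$ as in Lemma~\ref{lem:family}. The case $j=m$ is clear. For $j<m$, choose $u_{j+1},\dots,u_m\in\m$ that attain $\ell_j(Q)$. By semicontinuity, the subscheme of $Z_t$ given by the equations $u_i=c_i$ has length at most $\ell_j(Q)$ when $t$ and the $c_i$ are small. Take $c_i=u_i(z)$, where $z$ is a point of $Z_t$.
\end{proof}

For an $\m$-primary ideal $J$, let $e_j(J)$ be the multiplicity of its restriction to a general $j$-plane through $0$. Multiplicity bounds colength in a regular local ring, so
\begin{equation}\label{eq:mixed}
\ell_j(\O/J)\le e_j(J)\,.
\end{equation}
We have $e_1(J)=\ord\O/J$, Teissier's inequalities $e_j^2\le e_{j-1}e_{j+1}$ \cite{Te2}, and Lech's inequality $e_m(J)\le m!\dim\O/J$ \cite{Le}. Applied to each local factor, they give
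\begin{equation}\label{eq:order}
\ell_j(R)\le(\ord R)^{\frac{m-j}{m-1}}\,(m!\dim R)^{\frac{j-1}{m-1}}\qquad(1\le j<m).
\end{equation}

\section{Staircases and folds}

\subsection{Staircases}
A \emph{staircase} is a finite set $\Omega\subset\NN^m$ that is closed under decreasing coordinates. Let $Q_\Omega$ be the quotient of $\O$ by the monomials $x^\alpha$ with $\alpha\notin\Omega$. We identify $\NN^j$ with the set of $\alpha\in\NN^m$ whose last $m-j$ coordinates vanish.

For positive real weights $w=(w_1,\dots,w_m)$ let $\Sigma_w(D)=\{\alpha: w\cdot\alpha<D\}$. Comparing the unit cubes at lattice points with a real simplex gives
\begin{equation}\label{eq:count}
D^m\le m!\,w_1\cdots w_m\,|\Sigma_w(D)|\le(D+w_1+\dots+w_m)^m\,.
\end{equation}

\begin{lemma}\label{lem:monomial}
\begin{enumerate}[(1)]
\item A local algebra $R$ of corank at most $m$ degenerates to some $Q_\Omega$ with $|\Omega\cap\NN^j|=\ell_j(R)$ for all $j$.
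\item A product $\prod_pQ_{\Omega_p}$ degenerates to some $Q_\Omega$ with $\Omega\cap\NN^{m-1}=\bigcup_p(\Omega_p\cap\NN^{m-1})$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) A general $m$-tuple in the maximal ideal generates $R$ and attains all the minima $\ell_j(R)$. Use it to write $R=\O/J$. Order the monomials by the exponent of $x_m$, then by that of $x_{m-1}$, and so on. Degenerate $J$ to the ideal generated by the least monomials of its elements. Each monomial in $x_1,\dots,x_j$ precedes each monomial containing a later variable. Hence this operation commutes with setting $x_{j+1}=\dots=x_m=0$.

(2) Let $h_p(\alpha)$ be the number of points of $\Omega_p$ over $\alpha\in\NN^{m-1}$. The ideal
\[
\bigoplus_{\alpha\in\NN^{m-1}}x^\alpha\prod_p(x_m-pt)^{h_p(\alpha)}\,\CC[t,x_m]
\]
defines the required family.
\end{proof}

\subsection{Folds}
Fix $1\le k<m$. If we fix all coordinates other than $\alpha_k$ and $\alpha_{k+1}$, we obtain a \emph{$k$-slice} of $\Omega$. It is described by a partition $\lambda_0\ge\lambda_1\ge\cdots$, where $\lambda_j$ is the number of its points with $\alpha_k=j$. The differences $\lambda_j-\lambda_{j+1}$, $j\ge0$, are the \emph{gaps} of the slice.

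\begin{df}
Let $a\ge1$ be an integer. Put $\beta_j=\lambda_j+aj$ for all $j\ge0$. Let $\beta'_0\le\beta'_1\le\cdots$ be the nondecreasing rearrangement of this sequence, and put $\lambda_j'=\beta_j'-aj$. The \emph{fold} $F_{k,a}$ replaces $\lambda$ by $\lambda'$ in every $k$-slice. A \emph{folding} is a finite composition of folds.
\end{df}

\begin{ex}
For $\lambda=(5)$ and $a=2$ we have $\beta=(5,2,4,6,\dots)$, so $\lambda'=(2,2,1)$. Correspondingly, $(x^2+ty,x^5)$ tends to $(x^2,xy^2,y^3)$ as $t\to0$.
\end{ex}

\begin{pro}\label{pro:fold}
The set $F_{k,a}\Omega$ is a staircase, and $Q_\Omega$ degenerates to $Q_{F_{k,a}\Omega}$. Folds preserve inclusions and the size of each $k$-slice.
\end{pro}
\begin{proof}
Write $y=x_k$ and $x=x_{k+1}$. Apply the automorphism $y\mapsto x^a+ty$, $t\neq0$, to the monomial ideal of $\Omega$. It preserves the exponents of the other variables, and the grading with $\deg x=1$, $\deg y=a$. So the limit at $t=0$ can be computed in one slice and one degree $u$.

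Put $\eta=y/x^a$. In degree $u$ the ideal is spanned by the $x^u\eta^j$ with $j$ in the set $S=\{j:\beta_j\le u\}$. After the substitution it is spanned by the $x^u(1+t\eta)^j$, $j\in S$. The matrix $\binom{j}{i}$, with $j\in S$ and $0\le i<|S|$, is invertible by Vandermonde's formula. Therefore the limit is spanned by the $x^u\eta^j$ with $j<|S|$, that is, with $\beta'_j\le u$. This is the monomial ideal of $\lambda'$, and it has the same codimension in each degree. Finally, sorting preserves termwise inequalities between sequences, so folds preserve inclusions.
\end{proof}

\subsection{Moves}
For the rest of this section fix positive integers $g_1,\dots,g_{m-1}$ and positive weights with $w_i=g_iw_{i+1}$. Put
\[
\Theta=(1+1/g)^{\binom m2},\qquad g=\min_i g_i\,.
\]
We use two moves on monomials. The move $\sigma_i$ replaces a factor $x_i$ by $x_{i+1}^{g_i}$. The move $\tau_i$ replaces a factor $x_{i+1}^{g_i+1}$ by $x_i$. In terms of $i$-slices, a staircase is
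\begin{itemize}
\item closed under $\sigma_i$ if and only if $\lambda_j-\lambda_{j+1}\ge g_i$ whenever $\lambda_{j+1}>0$;
\item closed under $\tau_i$ if and only if all gaps are at most $g_i+1$.
\end{itemize}
The next lemma is the main combinatorial step.

\begin{lemma}\label{lem:key}
Suppose that $\Omega$ is closed under $\sigma_i$ for all $i\ge k_0$. There is a folding, composed of folds $F_{k,a}$ with $k\ge k_0$, whose result is closed under both $\sigma_i$ and $\tau_i$ for all $i\ge k_0$.
\end{lemma}
\begin{proof}
Suppose that $\Omega$ is not closed under $\tau_k$ for some $k\ge k_0$. Let $a+1$ be the largest gap among all $k$-slices, so that $a\ge g_k+1$. We claim that $F_{k,a}\Omega$ is still closed under every $\sigma_i$ with $i\ge k_0$.

\emph{The case $i=k$.} Put $s=a-g_k\ge1$. In each slice we have $\beta_{j+1}-\beta_j\ge-1$ for all $j$, and $\beta_{j+1}-\beta_j\le s$ when $\lambda_{j+1}>0$. We must show that $\beta'_{j+1}-\beta'_j>s$ implies $\lambda'_{j+1}=0$. If this inequality holds, the interval $(\beta'_j,\beta'_{j+1})$ has length at least $2$ and contains no term of $\beta$. The sequence $\beta$ cannot cross it downwards. So the $j+1$ terms below the interval are $\beta_0,\dots,\beta_j$. Hence $\beta_{j+1}-\beta_j>s$, which forces $\lambda_{j+1}=0$. The terms above the interval are then $a(j+1),a(j+2),\dots$, and $\lambda'_{j+1}=0$.

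\emph{The case $i=k+1$.} Closure under $\sigma_i$ says that certain pairs of $k$-slices $\lambda,\nu$ satisfy $\nu_j\ge\lambda_j-1$ for all $j$. Equivalently $\beta_j(\nu)\ge\beta_j(\lambda)-1$ for all $j$. Sorting preserves this.

\emph{The case $i=k-1$.} Now the condition on pairs of $k$-slices is $\nu_{j+g_i}\ge\lambda_j$ for all $j$, that is, $\beta_{j+g_i}(\nu)\ge\beta_j(\lambda)+ag_i$. Delete the first $g_i$ terms of $\beta(\nu)$ and sort the rest. The term with index $j$ of the result is at least $\beta'_j(\lambda)+ag_i$, and it is at most $\beta'_{j+g_i}(\nu)$. So the condition is preserved.

For the other values of $i$, closure under $\sigma_i$ is a system of inclusions between $k$-slices. This proves the claim.

In some slice the sequence $\beta$ has a descent. By the rearrangement inequality, the fold strictly increases $\sum_{\alpha\in\Omega}\alpha_k$. It does not change $\sum_{\alpha\in\Omega}\alpha_i$ for $i<k$. Thus the vector $\sum_{\alpha\in\Omega}\alpha$ increases lexicographically. There are finitely many staircases of a given size, so repeating the step leads to the required staircase.
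\end{proof}

\begin{lemma}\label{lem:simplex}
Let $\Omega$ be a staircase in the last $n$ variables $x_k,\dots,x_m$, closed under $\sigma_i$ and $\tau_i$ for all $i\ge k$. Let $L$ be $w_m$ times the number of its points on the $x_m$-axis. Then
\[
\Omega\subset\Sigma_w(L),\qquad L^n\le n!\,\Theta\,w_k\cdots w_m\,|\Omega|\,.
\]
\end{lemma}
\begin{proof}
We may assume that $w_m=1$. The moves $\sigma_i$ take $x^\alpha$ to $x_m^{w\cdot\alpha}$, which gives the inclusion. Put $w_i'=\prod_{j=i}^{m-1}(g_j+1)$. The moves $\tau_i$ take $x_m^{w'\cdot\alpha}$ to $x^\alpha$, so $\Sigma_{w'}(L)\subset\Omega$. Now apply \eqref{eq:count} in $n$ variables, together with $w'_k\cdots w'_m\le\Theta\,w_k\cdots w_m$.
\end{proof}

\subsection{Folding into a simplex}
\begin{pro}\label{pro:round}
Suppose that $\Omega\cap\NN^{m-1}\subset\Sigma_w(D)$ with $D\ge w_1$. There is a folding $F$ such that $F\Omega\subset\Sigma_w(L)$, where
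\[
L=\Theta\left((m!\,w_1\cdots w_m|\Omega|)^{1/m}+2m^3D\right).
\]
\end{pro}
\begin{proof}
Put $p_i=\lceil D/w_i\rceil$, so that $w_ip_i\le2D$. Call a staircase \emph{$k$-good} if its points satisfy $\alpha_i<p_i$ for $i<k$, and it is closed under $\sigma_i$ and $\tau_i$ for $k\le i<m$. The staircase $\Omega^m=\Omega$ is $m$-good. For $k=m,\dots,2$ we construct a $(k-1)$-good staircase $\Omega^{k-1}$ that contains a folding of $\Omega^k$. Write $V_k=w_1\cdots w_m|\Omega^k|$.

Let $n=m-k+1$ and $P=\{\alpha\in\NN^{k-1}:\alpha_i<p_i\text{ for all }i\}$. Over each $\alpha\in P$ the set $\Omega^k$ is a staircase in the last $n$ variables. Let $L_\alpha$ be the number attached to it by Lemma~\ref{lem:simplex}. It is a nonincreasing function of $\alpha$. Define
\[
\widetilde\Omega=\Big\{(\alpha,\gamma)\in P\times\NN^n:\ \sum_{i\ge k}w_i\gamma_i<L_\alpha+w_{k-1}(p_{k-1}-1-\alpha_{k-1})\Big\},
\]
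where the coordinates of $\gamma$ are indexed by $k,\dots,m$. This is a staircase containing $\Omega^k$. It is closed under $\sigma_i$ for $i\ge k$, because these moves preserve weight. It is also closed under $\sigma_{k-1}$, which raises the left side of the inequality by $w_{k-1}$ and the right side by at least $w_{k-1}$. Lemma~\ref{lem:key} folds $\widetilde\Omega$ to a $(k-1)$-good staircase $\Omega^{k-1}$ of the same size. It contains a folding of $\Omega^k$, as folds preserve inclusions.

Put $W=w_1\cdots w_{k-1}$. By \eqref{eq:count} and Lemma~\ref{lem:simplex},
\[
V_{k-1}\le\frac{W}{n!}\sum_{\alpha\in P}\big(L_\alpha+(m+1)D\big)^n,\qquad
\frac{W}{n!}\sum_{\alpha\in P}L_\alpha^n\le\Theta V_k\,.
\]
Since $W|P|\le(2D)^{m-n}$, Minkowski's inequality gives
\[
V_{k-1}^{1/n}\le(\Theta V_k)^{1/n}+\big(2(m+1)D\big)^{m/n}.
\]
Raising to the power $n/m\le1$, we get $V_{k-1}^{1/m}\le(\Theta V_k)^{1/m}+2(m+1)D$. After $m-1$ steps,
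\[
V_1^{1/m}\le\Theta^{(m-1)/m}\big(V_m^{1/m}+2m^2D\big).
\]
By Lemma~\ref{lem:simplex}, the staircase $\Omega^1$ lies in $\Sigma_w\big((m!\,\Theta V_1)^{1/m}\big)$. As $(m!)^{1/m}\le m$, it lies in $\Sigma_w(L)$.
\end{proof}

\section{Hierarchy at weighted fat points}

\subsection{The main estimate}
For positive weights $v$ and $d>0$, let $\fa_d(v)\subset\O$ be the ideal generated by the monomials $x^\alpha$ with $v\cdot\alpha\ge d$. The algebra $Q_{v,d}=\O/\fa_d(v)$ is a \emph{weighted fat point}. For $v_1\ge\dots\ge v_m$ and $R$ of corank at most $m$, put
\[
\rho_j(v)=\big(j!\,v_1\cdots v_j\,\ell_j(R)\big)^{1/j},\qquad \rho(v)=\max_{j<m}\rho_j(v)\,.
\]
Note that $\rho(v)\ge v_1$.

\begin{thm}\label{thm:fat}
Let $v_1\ge\dots\ge v_m>0$ be real weights and let $R$ have corank at most $m$. Write $\rho_m=\rho_m(v)$ and $\rho=\rho(v)$.
\begin{enumerate}[(1)]
\item If $Q_{v,d}\hi R$, then $d\ge\max(\rho_m,\rho)-(v_1+\dots+v_m)$.
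\item If $d\ge\rho_m+C\big(\rho^{1/m}\rho_m^{1-1/m}+\rho\big)$, then $Q_{v,d}\hi R$. The constant $C$ depends only on $m$.
\end{enumerate}
\end{thm}

Part (1) follows from Proposition~\ref{pro:semicont} and \eqref{eq:count}, since $\ell_j(Q_{v,d})\le|\Sigma_v(d)\cap\NN^j|$. For part (2) we need two lemmas.

\begin{lemma}\label{lem:divisible}
Suppose that $w_i=g_iw_{i+1}$ with positive integers $g_i$. Then $Q_{w,L}\hi R$ for $L=\Theta\,\rho_m(w)+C\rho(w)$.
\end{lemma}
\begin{proof}
Degenerate each local factor $R_p$ to $Q_{\Omega_p}$ as in Lemma~\ref{lem:monomial}(1). We claim that for each $j<m$ there is a folding in the first $j$ variables after which $\Omega_p\cap\NN^j\subset\Sigma_w(C\rho(w))$.

For $j=1$ this holds with no folds. Folds in the first $j$ variables commute with intersection with $\NN^j$, and they preserve the size of this intersection. The step from $j-1$ to $j$ is therefore Proposition~\ref{pro:round} in $j$ variables, applied to $\Omega_p\cap\NN^j$. Here we use $|\Omega_p\cap\NN^j|\le\ell_j(R)$ and $\Theta\le2^{\binom m2}$.

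Perform these foldings for $j=m-1$, separately for each $p$, and collide the results by Lemma~\ref{lem:monomial}(2). Thus $Q_\Omega\hi R$ for a staircase with $|\Omega|=\dim R$ and $\Omega\cap\NN^{m-1}\subset\Sigma_w(C\rho(w))$. Apply Proposition~\ref{pro:round} once more.
\end{proof}

\begin{lemma}\label{lem:change}
Let $v_1\ge\dots\ge v_m$, and let $N_1,\dots,N_{m-1}$ be positive integers with product $N$. Put $\tilde v=(N_1v_1,\dots,N_{m-1}v_{m-1},v_m/N)$. Then
\[
Q_{v,L'}\hi Q_{\tilde v,L}\qquad\text{for }L'=L+N_1v_1+\dots+N_{m-1}v_{m-1}\,.
\]
\end{lemma}
\begin{proof}
Put $u=(N_1v_1,\dots,N_{m-1}v_{m-1},v_m)$ and consider the maps
\[
\pi_t=(y_1,\dots,y_m)=(x_1^{N_1}-tx_2,\ \dots,\ x_{m-1}^{N_{m-1}}-tx_m,\ x_m)\,.
\]
The ring $\CC[t,x]$ is free of rank $N$ over $\CC[t,y]$, and $\pi_t^{-1}(0)=\{0\}$. So the algebras $B_t=\O/\pi_t^*\fa_L(u)$ form a flat family. For $t\ne0$ they are isomorphic to each other, by rescaling the variables. The algebra $B_0$ is monomial, and its staircase lies in $\Sigma_v(L')$. Hence $Q_{v,L'}\hi B_0\hi B_1$.

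For $t=1$ the functions $z=(y_1,\dots,y_{m-1},x_1)$ are coordinates, and $y_m\equiv z_m^N$ modulo $(z_1,\dots,z_{m-1})$. Give $z$ the weights $\tilde v$. Then $y_i$ has weighted order at least $u_i$ for every $i$. For $i=m$ this uses $N_jv_j\ge v_m$ for $j<m$. Therefore $B_1$ surjects onto $Q_{\tilde v,L}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fat}(2)]
Let $G\ge1$ be an integer, and define $\tilde v$ as in Lemma~\ref{lem:change} with $N_i=G^{m-i}$. Then $\prod\tilde v_i=\prod v_i$ and $\tilde v_i/\tilde v_{i+1}\ge G$. Put
\[
g_i=\lceil\tilde v_i/\tilde v_{i+1}\rceil,\qquad w_m=\tilde v_m,\qquad w_i=g_iw_{i+1}\,.
\]
We have $\tilde v_i\le w_i\le(1+1/G)^m\tilde v_i$. Consequently
\[
\Theta\,\rho_m(w)\le(1+C/G)\rho_m,\qquad \rho(w)\le CG^{m-1}\rho,\qquad \sum N_iv_i\le CG^{m-1}\rho\,.
\]
The algebra $Q_{w,L}$ is a quotient of $Q_{\tilde v,L}$. Lemmas~\ref{lem:divisible} and \ref{lem:change} now give $Q_{v,d}\hi R$ for all
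\[
d\ge(1+C/G)\rho_m+CG^{m-1}\rho\,.
\]
Take $G=\lceil(\rho_m/\rho)^{1/m}\rceil$.
\end{proof}

\subsection{Consequences}
The first corollary is immediate from Theorem~\ref{thm:fat}. It also holds for $m=1$, by collision of points on a line.

\begin{cor}\label{cor:coarse}
There is $c_0=c_0(m)>0$ with the following property. If $v_1\ge\dots\ge v_m$ and $v_1\cdots v_j\,\ell_j(R)\le c_0$ for $j=1,\dots,m$, then $Q_{v,1}\hi R$.
\end{cor}

For positive integers $M$ and $s$ define the \emph{needle}
\[
E_{M,s}=\O/(x_1,\dots,x_{m-1},x_m^M)^s\,.
\]
It equals $Q_{v,1}$ for $v=(1/s,\dots,1/s,1/(Ms))$.

\begin{cor}\label{cor:needle}
Given $m$, $M$ and $\varepsilon>0$, there is $\delta>0$ such that $E_{M,s}\hi R$ whenever $R$ has corank at most $m$, $\ord R\le\delta s$ and $\dim R\le(1-\varepsilon)Ms^m/m!$.
\end{cor}
\begin{proof}
We have $\rho_m\le(1-\varepsilon)^{1/m}$. For $\delta\le1$ and $j<m$, inequality \eqref{eq:order} gives $\ell_j(R)\le M\delta^{1/(m-1)}s^j$. So $\rho$ tends to $0$ with $\delta$, uniformly in $s$ and $R$. Apply Theorem~\ref{thm:fat}(2) with $d=1$.
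\end{proof}

\begin{cor}\label{cor:interp}
Let $X$ be a smooth projective variety of dimension $m$, let $\mathcal L$ be a very ample line bundle, and let $\varepsilon>0$. There is $\delta>0$ with the following property. If $R$ has corank at most $m$, $\ord R\le\delta k$ and $\dim R\le(1-\varepsilon)h^0(X,\mathcal L^k)$, then some subscheme $Z\subset X$ isomorphic to $\Spec R$ imposes independent conditions on $H^0(X,\mathcal L^k)$.
\end{cor}
\begin{proof}
Choose sections $s_1,\dots,s_{m-1}$ of $\mathcal L$ that cut out a smooth connected curve $Y$, of degree $M$. At a point $z\in Y$ trivialize $\mathcal L$, and take local coordinates with $x_i=s_i$ for $i<m$. By Serre vanishing and Riemann--Roch there is $k_1$ such that $H^0(X,\mathcal L^j)$ surjects onto $\O_{Y,z}/(x_m^{M(j-k_1)})$ for all $j>k_1$.

Filter $E_{M,k-k_1}$ by the powers of $(x_1,\dots,x_{m-1})$. The subspaces $s^\alpha H^0(X,\mathcal L^{k-|\alpha|})$ surject onto the graded pieces, so $H^0(X,\mathcal L^k)$ surjects onto $E_{M,k-k_1}$.

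Since $\ord R\ge1$, a small $\delta$ forces $k$ to be large. As $h^0(X,\mathcal L^k)\sim Mk^m/m!$, Corollary~\ref{cor:needle} gives $E_{M,k-k_1}\hi R$. In the family of Lemma~\ref{lem:family}, the scheme $Z_0$ imposes independent conditions. Hence so does $Z_t$ for small $t$.
\end{proof}

\section{Hierarchy at powers of an ideal}

\begin{thm}\label{thm:powers}
Let $I\subset\O$ be an $\m$-primary ideal and let $\varepsilon>0$. There is $\delta>0$ such that for every $k\ge1$ and every Artin algebra $R$ of corank at most $m$ with
\[
\ord R\le\delta k,\qquad \dim R\le(1-\varepsilon)\dim\O/I^k,
\]
we have $\O/I^k\hi R$.
\end{thm}

By Corollary~\ref{cor:needle}, it is enough to fill most of $\O/I^k$ with a single needle. We do this in two steps.

\subsection{Curvilinear schemes along a singular curve}
An ideal $J\subset\O$ of colength $M$ is \emph{curvilinear} if it equals $(x_1,\dots,x_{m-1},x_m^M)$ in some coordinates. Let $\mathcal C_M$ be the closure of the set of such ideals in the punctual Hilbert scheme. It is a projective variety.

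\begin{lemma}\label{lem:curve}
Let $P\subset\O$ be the ideal of a reduced curve germ $\Gamma$, with $\delta$-invariant $\delta_\Gamma$. Let $h\in\m$, and suppose that $M=\dim\O/(P,h)$ is finite. Then some $J\in\mathcal C_M$ contains $\m^{\delta_\Gamma+1}(P,h)$.
\end{lemma}
\begin{proof}
Let $T_1,\dots,T_q$ be parameters on the normalized branches of $\Gamma$. Let $n_i$ be the order of $h$ on the $i$-th branch, so that $M=\sum n_i$.

We first construct an abstract family. It is the smoothing of the coordinate axes by a rational curve; compare \cite{BS,Tu} for limits of curvilinear schemes of this kind. Choose distinct $a_i\in\CC$ and a common multiple $K$ of the $n_i$, and put $k_i=K/n_i$. Let $\mathcal S$ be the $\CC\{t\}$-algebra generated by the rational functions $\widetilde T_i=t^{k_i}/(\zeta-a_i)$ of a variable $\zeta$. They satisfy
\[
(a_i-a_j)\widetilde T_i\widetilde T_j=t^{k_j}\widetilde T_i-t^{k_i}\widetilde T_j\,.
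\]
By partial fractions, $\mathcal S$ is free with basis $1$ and the $\widetilde T_i^{\,j}$, $j\ge1$. Thus $\mathcal S/t\mathcal S=\CC[T_1,\dots,T_q]/(T_iT_j:i\ne j)$. Expand
\[
H=t^K\prod_i(\zeta-a_i)^{-n_i}=\sum_i\sum_{j=1}^{n_i}c_{ij}\,t^{K-k_ij}\,\widetilde T_i^{\,j},\qquad c_{ij}\in\CC\,.
\]
So $H\in\mathcal S$, and $H\equiv\sum_ic_iT_i^{n_i}$ modulo $t$, where all $c_i=c_{in_i}$ are nonzero. This is a nonzerodivisor modulo $t$, so $\B=\mathcal S/(H)$ has no $t$-torsion. For $t\ne0$ the only zero of $H$ is $\zeta=\infty$, of order $M$. Hence the generic fiber of $\B$ is curvilinear of rank $M$, generated by $\widetilde T_1$. In particular $\widetilde T_i^M=0$ in $\B$ for all $i$, and $\B$ is free of rank $M$. Its special fiber is
\[
B_0=\CC[T_1,\dots,T_q]\Big/\Big(T_iT_j\ (i\ne j),\ \sum c_iT_i^{n_i}\Big).
\]

The normalization of $\Gamma$ embeds $\O/P$ in $\CC\{T_1,\dots,T_q\}/(T_iT_j:i\neq j)$ with codimension at most $\delta_\Gamma$. This gives a homomorphism $\varphi:\O\to B_0$ whose cokernel has dimension at most $\delta_\Gamma$. Since $T_i^{n_i+1}=0$ in $B_0$, the kernel of $\varphi$ contains $\m\,(P,h)$.

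Lift the elements $\varphi(x_i)$ to nilpotent elements $u_i\in\B$. After adding $t\widetilde T_1$ to $u_1$ if necessary, $u_1$ generates the generic fiber. The subalgebra $\mathcal A=\CC\{t\}[u_1,\dots,u_m]$ of $\B$ is then free of rank $M$, and its generic fiber is curvilinear. Therefore $\mathcal A/t\mathcal A=\O/J$ with $J\in\mathcal C_M$.

The induced map $\O/J\to B_0$ is given by $\varphi$. Its source and target both have dimension $M$, so its kernel $\ker\varphi/J$ has dimension at most $\delta_\Gamma$. This $\O$-module is therefore annihilated by $\m^{\delta_\Gamma}$, and the lemma follows.
\end{proof}

\subsection{Needles in a complete intersection}
\begin{pro}\label{pro:ci}
Let $\fb=(f_1,\dots,f_m)\subset\m$ have finite colength $N$. There is an integer $c\ge0$ such that for all $n\ge2$ and $s\ge1$ we have
\[
\O/\fb^{(n+c+1)s+nm}\hi E_{M,s},\qquad M=Nn^m\,.
\]
\end{pro}
\begin{proof}
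The substitution $y_i=f_i$ makes $\O$ a free $\CC\{y_1,\dots,y_m\}$-module of rank $N$. The discriminant $\Delta(y)$ of its trace form is nonzero. Let $c$ be the order of $\Delta$. After a linear change of the $f_i$, we may assume that $\Delta$ contains the monomial $y_1^c$. Put
\[
P_t=(f_1^n-tf_2,\ \dots,\ f_{m-1}^n-tf_m),\qquad \fc_t=P_t+(f_m^n)\,.
\]

Let $t\ne0$. The equations $y_i^n=ty_{i+1}$, $i<m$, define a smooth curve with parameter $y_1$, tangent to the $y_1$-axis. So $\O/P_t$ is a free $\CC\{y_1\}$-algebra of rank $N$ whose discriminant has order $c$. It follows that $P_t$ defines a reduced curve $\Gamma_t$. Passing to the normalization lowers the order of the discriminant by $2\delta_{\Gamma_t}$, so $\delta_{\Gamma_t}\le c$. The point is that this bound depends on neither $n$ nor $t$. Moreover $\fc_t=(P_t,f_1^{n^m})$ has colength $M$. By Lemma~\ref{lem:curve}, some ideal in $\mathcal C_M$ contains $\m^{c+1}\fc_t$.

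The pairs $(t,J)$ with $\m^{c+1}\fc_t\subset J$ form a closed subset of $\CC\times\mathcal C_M$. Its projection to $\CC$ is closed and contains every $t\ne0$, so it contains $0$. Thus some $J\in\mathcal C_M$ contains $\fb^{c+1}(f_1^n,\dots,f_m^n)$. Since $(f_1^n,\dots,f_m^n)^s\supset\fb^{n(s+m)}$, we get
\[
J^s\supset\fb^{(n+c+1)s+nm}\,.
\]
Write $J$ as the limit of a one-parameter family of curvilinear ideals $J_z$, $z\ne0$. Then $\O/J_z^s\simeq E_{M,s}$, and the flat limit of the ideals $J_z^s$ contains $J^s$. So $E_{M,s}$ degenerates to a quotient of $\O/J^s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:powers}]
We may assume that $\varepsilon<1$. Let $\fb\subset I$ be a reduction generated by $m$ elements \cite[Ch.~8, 11]{HS}. Its colength $N$ is the multiplicity of $I$, and there is $k_0$ with $I^{k+k_0}\subset\fb^k$ for all $k$. Take $c$ from Proposition~\ref{pro:ci}, and fix $n\ge2$ so large that
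\[
(1-\varepsilon)\Big(\frac{n+c+1}{n}\Big)^m<1-\frac\varepsilon2\,.
\]
Put $M=Nn^m$. For large $k$, let $s$ be the largest integer with $k_0+(n+c+1)s+nm\le k$. Then $\O/I^k\hi E_{M,s}$.

As $k\to\infty$ we have $k/s\to n+c+1$ and $\dim\O/I^k\sim Nk^m/m!$. Hence for large $k$ the hypotheses imply
\[
\dim R\le(1-\varepsilon/2)Ms^m/m!,\qquad \ord R\le(n+c+2)\,\delta s\,.
\]
If $\delta$ is small enough, Corollary~\ref{cor:needle} gives $E_{M,s}\hi R$. Small values of $k$ are excluded by decreasing $\delta$, because $\ord R\ge1$.
\end{proof}

\begin{rem}\label{rem:sharp}
Both restrictions in Theorem~\ref{thm:powers} are needed. If $R=(\O/\m^s)^2$, a line meets the scheme $Z_t$ of Lemma~\ref{lem:family} in length $2s$. So $\O/\m^k\hi R$ forces $k\ge2s$, whereas the ranks allow $k\approx2^{1/m}s$. Thus the order must be bounded.

Next, suppose that $\O/(x_1^k,\dots,x_m^k)\hi(\O/\m^s)^r$. By Lemma~\ref{lem:family}, the $x_i^k$ deform to functions vanishing to order $s$ at $r$ points, so $rs^m\le k^m$. For large $s$, only about $1/m!$ of the rank $k^m$ can be filled. Thus the powers $I^k$ cannot be replaced by an arbitrary sequence of ideals of growing order.
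\end{rem}

\section{Hierarchy from weights}

In this section $1\le b_1\le\dots\le b_m$ are real numbers, $v_i=1/b_i$, and $P_j=b_1\cdots b_j$. The following lemma lets us discard the variables for which $b_i$ is small.

\begin{lemma}\label{lem:drop}
Let $0<c_1\le1$, $B=2/c_1$ and $c=c_1/(2B^m)$. Let $k$ be the number of indices with $b_i\le B$. Suppose that positive integers $L_j$ satisfy $L_j-1\le cP_j$ for $j<m$, and $L_m\le cP_m$. Then $k<m$, $L_j=1$ for $j\le k$, and $L_j\le c_1b_{k+1}\cdots b_j$ for $j>k$.
\end{lemma}
\begin{proof}
For $j\le k$ we have $cP_j\le c_1/2<1$, which gives the first two claims. For $j>k$ the number $p=b_{k+1}\cdots b_j$ exceeds $B$. So $L_j\le1+c_1p/2\le c_1p$.
\end{proof}

\subsection{Artin algebras}
\begin{df}
Let $\kappa\ge1$. The algebra $Q=\O/I$ is \emph{$\kappa$-balanced} with weights $v$ if $\fa_\kappa(v)\subset I\subset\fa_1(v)$.
\end{df}

\begin{ex}\label{ex:balanced}
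Let $I$ be $\m$-primary and generated by quasi-homogeneous polynomials with degrees in $[1,\kappa_0]$. Put $\|x\|=\max|x_i|^{b_i}$. By homogeneity, the largest absolute value of a generator at a point $x$ near $0$ is at least a constant times $\|x\|^{\kappa_0}$. So $\fa_{m\kappa_0}(v)$ is integral over $I^m$. By the Brian\c con--Skoda theorem \cite[Ch.~13]{HS} it lies in $I$. Thus $\O/I$ is $m\kappa_0$-balanced.

This covers all monomial complete intersections, with $\kappa=m$. It also covers the Milnor algebras of all quasi-homogeneous isolated singularities, with $\kappa=2m$. These algebras come with arbitrarily many moduli.
\end{ex}

\begin{thm}\label{thm:weights}
There is $c=c(m)>0$ with the following property. Let $Q$ be $\kappa$-balanced with weights $1/b_i$, and let $R$ be any Artin algebra of corank at most $m$.
\begin{enumerate}[(1)]
\item If $Q\hi R$, then $\ell_j(R)\le\ell_j(Q)\le(2\kappa)^j\,b_1\cdots b_j$ for $j=1,\dots,m$.
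\item If $\ell_j(R)-1\le c\,b_1\cdots b_j$ for $j<m$, and $\dim R\le c\,b_1\cdots b_m$, then $Q\hi R$.
\end{enumerate}
\end{thm}
\begin{proof}
The ideal $I$ contains $x_i^{\lceil\kappa b_i\rceil}$ for all $i$. So (1) follows from Proposition~\ref{pro:semicont}.

For (2), let $c_1\le1$ be at most the constant $c_0$ of Corollary~\ref{cor:coarse} in each of the dimensions $1,\dots,m$. Apply Lemma~\ref{lem:drop} with $L_j=\ell_j(R)$. Then $R$ has corank at most $m-k$. Its sectional lengths, computed with $m-k$ in place of $m$, are $L_{k+1},\dots,L_m$. By Corollary~\ref{cor:coarse} in the variables $x_{k+1},\dots,x_m$, we have $Q_{v,1}/(x_1,\dots,x_k)\hi R$. The algebra on the left is a quotient of $Q$.
\end{proof}

\begin{rem}
Some hypothesis on $Q$ is necessary. Let $m=2$, $Q=\O/(y\m^{b-1},x^N)$ with $N\ge b\ge2$, and $R=\O/(y^2,x^n)$. Then $\ell_1(Q)=b$ and $\dim Q\ge N$. The ideal of $Q$ contains $y(x^{b-1}+y^{b-1})$, which has Milnor number $(b-1)^2$. Every element of $(y^2,x^n)$ has Milnor number at least $n-1$. By Lemma~\ref{lem:family}, the relation $Q\hi R$ forces $n-1\le(b-1)^2$, however large $N$ is.
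\end{rem}

\subsection{Hypersurface singularities}
Let $f,g_1,\dots,g_r\in\m^2$ have isolated critical points. We say that $f$ \emph{deforms to} $(g_1,\dots,g_r)$ if the base of its versal deformation has points arbitrarily close to $0$ whose fiber has exactly $r$ singular points, analytically isomorphic to the germs $\{g_p=0\}$.

Let $\mu^{(j)}(f)$ be the Milnor number of the restriction of $f$ to a general $j$-plane, and let $\Jac(f)$ be the Jacobian ideal. By Teissier \cite{Te1}, we have $\mu^{(j)}(f)=e_j(\Jac(f))$, and these numbers are upper semicontinuous. So if $f$ deforms to $(g_1,\dots,g_r)$, then
\[
\mu^{(j)}(g_p)\le\mu^{(j)}(f)\quad(j<m),\qquad \sum_p\mu(g_p)\le\mu(f)\,.
\]
We call $f$ \emph{semi-quasihomogeneous} if, for some weights $v_i\in(0,1/2]$, it is the sum of a quasi-homogeneous polynomial of degree $1$ with an isolated critical point and of terms of higher weight.

\begin{thm}\label{thm:hyper}
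There is $c=c(m)>0$ with the following property. Let $f$ be semi-quasihomogeneous, and let $g_1,\dots,g_r$ be arbitrary isolated singularities in $m$ variables. If
\[
\mu^{(j)}(g_p)-1\le c\,\mu^{(j)}(f)\quad\text{for all $p$ and all $j<m$},\qquad \sum_p\mu(g_p)\le c\,\mu(f),
\]
then $f$ deforms to $(g_1,\dots,g_r)$.
\end{thm}

The link with the stable hierarchy is the next lemma. It holds in any number of variables.

\begin{lemma}\label{lem:realize}
If $f\in I$ and $\O/I\hi\prod_p\O/\Jac(g_p)^3$, then $f$ deforms to $(g_1,\dots,g_r)$.
\end{lemma}
\begin{proof}
Take $Z_t$ and $f_t$ from Lemma~\ref{lem:family}, and fix a small $t\ne0$. An isomorphism between two quotients of $\O$ lifts to an automorphism of $\O$. So at the $p$-th point $z_p$ of $Z_t$ there are local coordinates in which $Z_t$ has the ideal $\Jac(g_p)^3$. Choose a polynomial $G$ that agrees with $g_p$ modulo this ideal, for every $p$. Let $V$ be the space of polynomials that vanish on $Z_t$ and have degree at most the length of $Z_t$. It has no base points outside $Z_t$.

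Consider $F=f_t+\eta G+h$ with small $\eta\ne0$ and small general $h\in V$. By Sard's theorem, $\{F=0\}$ is smooth away from the points $z_p$. At $z_p$ we have $F/\eta-g_p\in\Jac(g_p)^3\subset\m\Jac(g_p)^2$. By Tougeron's implicit function theorem \cite[Ch.~III]{To}, the germ $F/\eta$ is therefore right equivalent to $g_p$. Finally, $F$ can be taken arbitrarily close to $f$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hyper}]
Order the weights so that $b_i=1/v_i$ is nondecreasing. As in Example~\ref{ex:balanced}, near $0$ the norm of the gradient of $f$ is at least a constant times $\|x\|$. So the monomials $x_i^{\lceil b_i\rceil}$ are integral over $\Jac(f)$. The functions $x_1,\dots,x_j$ are coordinates on a general $j$-plane, and hence $\mu^{(j)}(f)\le2^mP_j$.

Let $c_1\le1$ be at most $3^{-m}c_0$, for the constants $c_0$ of Corollary~\ref{cor:coarse} in dimensions $1,\dots,m$. Let $c$ be $2^{-m}$ times the constant of Lemma~\ref{lem:drop}. Apply that lemma with $L_j=\max_p\mu^{(j)}(g_p)$ for $j<m$ and $L_m=\sum_p\mu(g_p)$. Write
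\[
x'=(x_1,\dots,x_k),\qquad x''=(x_{k+1},\dots,x_m),\qquad q=x_1^2+\dots+x_k^2\,.
\]
Since $L_j=1$ for $j\le k$, the Hessian of each $g_p$ has rank at least $k$. By the splitting lemma we may assume that $g_p=q+g_p'(x'')$. Then $\mu^{(j)}(g'_p)=\mu^{(k+j)}(g_p)$.

For small $\eta\ne0$, the function $F=f+\eta q$ has nondegenerate Hessian in $x'$. It is therefore right equivalent to $q+f'(x'')$. Here $f'=F(\chi(x''),x'')$, and $\chi$ solves $\partial_{x'}F=0$. The components of $\chi$ lie in the ideal generated by the functions $\partial_if(0,x'')$, $i\le k$. These have weighted order at least $1-v_i\ge1/2$. As all weights are at most $1/2$, it follows that $f'\in\fa_1(v'')$, where $v''=(v_{k+1},\dots,v_m)$. The critical point of $f'$ is isolated, by semicontinuity of the Milnor number.

Now work in the variables $x''$, and put $R=\prod_p\CC\{x''\}/\Jac(g'_p)^3$. By \eqref{eq:mixed} and Lemma~\ref{lem:drop},
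\[
\ell_j(R)\le3^jL_{k+j}\le c_0\,b_{k+1}\cdots b_{k+j}\qquad(1\le j\le m-k).
\]
Corollary~\ref{cor:coarse} gives $Q_{v'',1}\hi R$. By Lemma~\ref{lem:realize}, the germ $f'$ deforms to $(g'_1,\dots,g'_r)$. Adding $q$, we see that the germ of $F$ at $0$ deforms to $(g_1,\dots,g_r)$. Since $\eta$ is arbitrarily small, openness of versality shows that $f$ does too.
\end{proof}

The singularities $A_n$ have $\mu^{(j)}=1$ for $j<m$, so we obtain the following.

\begin{cor}\label{cor:An}
Every semi-quasihomogeneous singularity $f$ in $m$ variables deforms to $(A_{n_1},\dots,A_{n_r})$ whenever $n_1+\dots+n_r\le c(m)\,\mu(f)$.
\end{cor}

\begin{con}
Does Corollary~\ref{cor:An} hold for all isolated singularities? Can the constant $\delta$ in Theorem~\ref{thm:powers} be chosen to depend only on $m$ and $\varepsilon$?
\end{con}

\end{document}
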